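\documentclass[11pt,centertags]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\title{Weighted entropy rigidity in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\inner}[1]{\left\langle #1 \right\rangle}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}
\maketitle

\section{Introduction}

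Let $f:(N,g)\to(M,g_0)$ be a map between closed, connected, oriented
$n$-manifolds, where $M$ is covered by an irreducible symmetric space
$X=G/K$ of noncompact type. Write $h(g)$ for the volume entropy of $g$, and
put $h_X=h(g_0)$. The Entropy Rigidity Conjecture of Katok, Gromov and
Besson--Courtois--Gallot (see \cite{CF3}) predicts that
\begin{equation}\label{eq:conj}
|\deg f|\Vol(M)\le\left(\frac{h(g)}{h_X}\right)^n\Vol(N).
\end{equation}
The Degree Theorem of Connell--Farb \cite{CF2} gives such a bound in higher
rank, with a constant that is not sharp.

The conjecture is the case $t=0$ of a family of inequalities. Let $Y$ be the
universal cover of $N$ and let $\phi:Y\to X$ be a lift of $f$. The
\emph{weighted entropy} of $f$ is
$$h_t(f)=\inf\left\{s\ :\ \int_Y
e^{-s\,d(y,z)+t\,h_X\,d(\phi y,\phi z)}\,dz<\infty\right\}.$$
It depends only on $g$, $t$ and the homotopy class of $f$. It equals $h(g)$
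when $t=0$, and it equals $(1+t)h_X$ when $f$ is a Riemannian covering. We
prove the sharp inequality for $t=\frac12$ and every complex simple group.

\begin{theorem}[The Weighted Entropy Theorem]\label{thm:main}
Suppose that $G$ is a complex simple Lie group, of any rank, and let
$t\in\{\frac12,1,\frac32,\dots\}$. Then for every $(N,g)$ and every
continuous map $f:N\to M$ of nonzero degree,
$$|\deg f|\Vol(M)\le\left(\frac{h_t(f)}{(1+t)h_X}\right)^n\Vol(N).$$
Equality holds if and only if $f$ is homotopic to a homothetic covering.
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}
\item We do not prove (\ref{eq:conj}). Theorem \ref{thm:main} is sharp and
imposes no condition on $g$, but it falls short of the conjecture; see
\S\ref{sec:caution}.
\item The theorem applies to $\SL_m(\C)/\SU(m)$ for every $m$, and to the five
exceptional complex groups.
\item The function $t\mapsto h_t(f)$ is a version of Burger's Manhattan curve
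\cite{Bu}.
\end{enumerate}

Inequality (\ref{eq:conj}) was proved in rank one by
Besson--Courtois--Gallot \cite{BCG2}. Its analogue for products of rank one
spaces is due to Connell--Farb \cite{CF1} when there is no hyperbolic plane
factor, and to Merlin \cite{Me} for products of hyperbolic planes. For
irreducible $X$ of higher rank, it is known in the conformal class of $g_0$
\cite{BCG1}. We know of no published sharp inequality of this kind that holds
for all metrics on such a space; compare the discussion in \cite{So}.

\bigskip\noindent
{\bf Averages of metrics.} Scale $g$ so that $h(g)=h_X$, and consider the
segment from $f^*g_0$ to $g$. The conjecture says that the volume at the
endpoint $g$ is at least $|\deg f|\Vol(M)$. We obtain this bound two thirds
of the way along the segment.

\begin{corollary}[Averages]\label{cor:average}
Suppose that $G$ is complex, $f$ is smooth and $h(g)\le h_X$. Then
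$$\Vol\left(N,\tfrac23g+\tfrac13f^*g_0\right)\ge|\deg f|\Vol(M).$$
If equality holds, then $\frac23g+\frac13f^*g_0$ is locally symmetric.
\end{corollary}

\bigskip\noindent
{\bf Lengths of closed curves.} Let $\ell(\gamma)$ be the least length of a
loop freely homotopic to $\gamma$, and put
$L(f)=\sup_{\gamma\ne1}\ell(f_*\gamma)/\ell(\gamma)$. Whether an inequality
between lengths forces one between volumes is a question of Croke, answered
for negatively curved surfaces in \cite{CD} and locally in \cite{GL}. For
complex groups, entropy can replace two thirds of the length hypothesis.

\begin{corollary}[Lengths]\label{cor:length}
Suppose that $G$ is complex and $\deg f\ne0$. Then
$$|\deg f|\Vol(M)\le
\left(\frac23\,\frac{h(g)}{h_X}+\frac13\,L(f)\right)^n\Vol(N),$$
with equality if and only if $f$ is homotopic to a homothetic covering.
\end{corollary}

\bigskip\noindent
{\bf Large rank.} When the rank $r$ of $X$ is large, the method applies with
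$t$ close to $0$. It then also covers most real groups, and it bounds the
degree by the ordinary entropy.

\begin{theorem}[Asymptotic form of the conjecture]\label{thm:large}
There are universal constants $r_0$ and $C$ with the following property. Let
$X$ be irreducible of rank $r\ge r_0$. If $G$ is locally isomorphic to
$\SO(p,q)$, $\SU(p,q)$ or $\Sp(p,q)$, assume that $(p-q)^2\le p+q$. Let
$f:N\to M$ be smooth and of nonzero degree, and put
$\Lambda=\max\{1,\ h_X\Lip(f)/h(g)\}$. Then
$$|\deg f|\Vol(M)\le e^{Cn^{8/9}}\Lambda^{Cr}
\left(\frac{h(g)}{h_X}\right)^n\Vol(N).$$
\end{theorem}

Here $n$ is comparable to $r^2$. So along any sequence of such maps with
$r\to\infty$ and $\log\Lambda=o(r)$,
$$h(g)\Vol(N)^{1/n}\ \ge\ (1-o(1))\,h_X\,\big(|\deg f|\Vol(M)\big)^{1/n},$$
and the constant $1$ cannot be improved. The theorem includes the Siegel
spaces $\Sp_{2r}(\R)/\mathrm{U}(r)$, and all split or complex groups of large
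rank.

\bigskip\noindent
{\bf Outline of the proofs.} As in \cite{BCG2,CF2}, we replace $f$ by a
canonical map $F$ and bound its Jacobian. The Jacobian of the barycenter map
is a ratio of two determinants, and in higher rank one does not control the
other. The map used here has a denominator with a universal lower bound.

\bigskip\noindent
{\bf Step 1 (The map):} A representation $V$ of $G$ embeds $X$ in the cone of
positive operators on $V$. We take a weighted arithmetic mean in this cone
and project it back to $X$ (\S\ref{sec:map}). Linear averages of positive
matrices were used by Savage \cite{Sa} to straighten simplices. Weights with
an exponent larger than the entropy were used by Burago--Ivanov \cite{BI2} in
real hyperbolic space.

\bigskip\noindent
{\bf Step 2 (The estimate):} The differential of the projection factors
through the differential of the operator logarithm, which preserves
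positivity. This bounds the sum of the singular values of $dF$
(\S\ref{sec:jac}). Bounding a Jacobian through a trace follows \cite{BI1}. For
complex $G$, the bound is sharp when the highest weight of $V$ is parallel to
the half-sum of the positive roots.

\bigskip\noindent
{\bf Step 3 (Removing the weight):} For Theorem \ref{thm:large}, we make the
mean converge by normalizing each operator at an auxiliary barycenter
(\S\ref{sec:bary}). This is one step of Tyler's iteration \cite{Ty}. In large
rank we can choose $V$ so that the auxiliary point has little influence.

\section{Symmetric spaces and positive operators}

\subsection{Notation}

We take $G$ to be either a simply connected complex group, or a real form of
one. Let $o\in X$ be the point fixed by $K$, and let
$\mathfrak g=\kk\oplus\pp$ be the Cartan decomposition. The metric on
$\pp=T_oX$ is a positive multiple of the Killing form. We give $\kk$ the
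negative of the same multiple. Fix a maximal abelian subspace
$\mathfrak a\subset\pp$ and positive restricted roots $\alpha$, with
multiplicities $m_\alpha$. Put $\rho=\frac12\sum m_\alpha\alpha$, so that
$h_X=2|\rho|$.

Let $V$ be a nontrivial irreducible complex representation of $G$. Give it a
Hermitian product for which $\kk$ acts by skew operators and $\pp$ by
Hermitian ones. We use the same letter for an element of $\mathfrak g$ or $G$
and for its action on $V$, and $\|\cdot\|$ is the operator norm. Let $\lambda$
be the highest restricted weight. All restricted weights lie in the convex
hull of its Weyl orbit, so
\begin{equation}\label{eq:norm}
\|e\|\le|\lambda|\,|e|\qquad(e\in\pp).
\end{equation}
Since $K$ acts irreducibly on $\pp$, there is a constant $c_V>0$ with
$$\tr(e^2)=c_V\dim V\,|e|^2\qquad(e\in\pp).$$

\subsection{Two families of representations}

If $G$ is complex, then every $m_\alpha$ equals $2$, and $\rho/2$ is the sum
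of the fundamental weights. So for $t\in\{\frac12,1,\dots\}$ there is a
holomorphic irreducible representation with $\lambda=t\rho$.

For general $G$, suppose that $\inner{\lambda,\alpha}/\inner{\alpha,\alpha}$
is a nonnegative integer for every positive root $\alpha$. By the
Cartan--Helgason theorem \cite[Ch.~V, \S4]{He}, $\lambda$ is the highest
restricted weight of a \emph{spherical} irreducible representation. Its
highest weight vector is killed by the centralizer $\mathfrak m$ of
$\mathfrak a$ in $\kk$.

\begin{lemma}\label{lem:casimir}
\begin{enumerate}
\item If $G$ is complex and $V$ is holomorphic, then
$n\,c_V=\inner{\lambda,\lambda+\rho}$.
\item If $V$ is spherical, then $c_V\dim G=\inner{\lambda,\lambda+2\rho}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ be a unit highest weight vector, and let $(e_i)$ and $(k_j)$ be
orthonormal bases of $\pp$ and $\kk$. Let $E$ be a unit vector in a positive
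root space $\mathfrak g_\alpha$. Its adjoint $E^*$ lies in
$\mathfrak g_{-\alpha}$, and $[E,E^*]$ is the vector of $\mathfrak a$ dual to
$\alpha$. The unit vectors $(E\pm E^*)/\sqrt2$ lie in $\pp$ and $\kk$. Since
$Ew=0$, each of them sends $w$ to a vector of squared length
$\frac12\inner{\lambda,\alpha}$. Summing over the root spaces and over
$\mathfrak a$ gives
$$\sum_i|e_iw|^2=|\lambda|^2+\inner{\lambda,\rho}.$$

In case (1), $K$ acts irreducibly on $V$ and commutes with $\sum e_i^2$. This
operator is therefore the scalar $\inner{\lambda,\lambda+\rho}$, and we take
its trace.

In case (2), $\mathfrak m w=0$, so $\sum_j|k_jw|^2=\inner{\lambda,\rho}$.
Hence the Casimir operator $\sum e_i^2-\sum k_j^2$ is the scalar
$\inner{\lambda,\lambda+2\rho}$. Because $[\pp,\pp]=\kk$, an invariant form is
determined on $\kk$ by its values on $\pp$. Thus
$-\tr(k_j^2)=c_V\dim V$, and again we take the trace.
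\end{proof}

\subsection{Mostow's projection}

Let $\mathcal P$ be the cone of positive definite Hermitian operators on $V$,
with the action $a\cdot P=aPa^*$ of $G$. The center of $G$ acts on $V$ by
scalars of modulus one, so the action on $\mathcal P$ factors through
$\Isom_0(X)$. For $x=ao$, put $\hat x=aa^*$. By (\ref{eq:norm}),
\begin{equation}\label{eq:order}
e^{-2|\lambda|d(x,x')}\,\hat x\ \le\ \hat x'\ \le\
e^{2|\lambda|d(x,x')}\,\hat x .
\end{equation}

Let $\pp^\perp$ be the orthogonal complement of $\pp$ in the Hermitian
operators, for the trace form. Mostow's decomposition theorem \cite{Mo} says
that
$$\pp\times\pp^\perp\to\mathcal P,\qquad
(e,Z)\mapsto\exp(e)\exp(Z)\exp(e)$$
is a diffeomorphism. Since $K$ preserves $\pp^\perp$, the formula
$\pr(a\cdot\exp Z)=ao$ defines a smooth $G$-equivariant map
$\pr:\mathcal P\to X$.

\section{The mean of a weighted orbit}\label{sec:map}

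In all of the statements above we may pass to finite covers of $M$ and $N$.
The inequalities are unchanged, and the equality case is treated in
\S\ref{sec:complex}. So assume that $\pi_1(M)\subset\Isom_0(X)$.

Let $g'$ be a continuous Riemannian metric on $N$, and let $s>0$. A
continuous function $w:Y\times Y\to(0,\infty)$ is an \emph{$(s,g')$-weight}
if
\begin{enumerate}
\item it is invariant under the diagonal action of $\pi_1(N)$;
\item $\log w(\cdot,z)$ is $s$-Lipschitz for $g'$, for every $z\in Y$;
\item the integral
$\displaystyle P(y)=\int_Yw(y,z)\,\widehat{\phi(z)}\,dz$ converges for every
$y\in Y$.
\end{enumerate}
The map $P:Y\to\mathcal P$ is then equivariant, and it is locally Lipschitz by
(2). So $\pr\circ P$ descends to a Lipschitz map $F:N\to M$. The geodesics
from $\phi(y)$ to $\pr P(y)$ give a homotopy from $f$ to $F$. We use the same
letter for $F$ and its lift.

\section{The Jacobian estimate}\label{sec:jac}

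For a linear map $A$ between Euclidean spaces, let $\|A\|_1$ be the sum of
its singular values. This is a norm. It satisfies
$\|\xi\otimes u\|_1=|\xi|\,|u|$ and $\|BA\|_1\le\|B\|\,\|A\|_1$. In dimension
$n$ we have
\begin{equation}\label{eq:amgm}
|\det A|\le(\|A\|_1/n)^n,
\end{equation}
with equality only if all the singular values are equal.

\begin{theorem}[The Trace Estimate]\label{thm:trace}
Let $F$ be the map defined by an $(s,g')$-weight. Then almost everywhere,
with respect to $g'$,
$$\|dF\|_1\le\frac{s\,|\lambda|}{2c_V}.$$
\end{theorem}

\subsection{The differential of the projection}

Fix $P=\exp Z$ with $Z\in\pp^\perp$, so that $\pr P=o$. The differential of
the logarithm at $P$ is
$$\mathcal L(S)=\int_0^\infty(P+\tau)^{-1}S\,(P+\tau)^{-1}\,d\tau .$$
Thus $\mathcal L(S)\ge0$ whenever $S\ge0$, and $\mathcal L(P)$ is the
identity. For Hermitian $S$, define $J(S)\in\pp$ by
$\inner{J(S),e}=\tr(eS)$. By (\ref{eq:norm}),
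\begin{equation}\label{eq:moment}
|J(S)|\le|\lambda|\tr S\qquad\text{whenever }S\ge0.
\end{equation}

\begin{lemma}\label{lem:dpr}
There is a symmetric operator $\mathcal C\ge2c_V\dim V$ on $\pp$ such that
$$d_P\pr=\mathcal C^{-1}\circ J\circ\mathcal L .$$
\end{lemma}

\begin{proof}
By Mostow's theorem, every Hermitian $S$ is the velocity at $\tau=0$ of a
curve $\exp(\tau e)\exp(Z+\tau Z')\exp(\tau e)$, with $e\in\pp$ and
$Z'\in\pp^\perp$. Then $d_P\pr(S)=e$ and
$$\mathcal L(S)=\mathcal L(eP+Pe)+Z'.$$
Since $J(Z')=0$, we get $J\mathcal L(S)=\mathcal Ce$, where
$\mathcal Ce=J\mathcal L(eP+Pe)$.

Choose an orthonormal eigenbasis of $P$, with eigenvalues $p_a$. Then
$$\inner{\mathcal Ce,e'}=\sum_{a,b}(p_a+p_b)\,
\frac{\log p_a-\log p_b}{p_a-p_b}\ e_{ab}\,\overline{e'_{ab}},$$
where the quotient means $1/p_a$ if $p_a=p_b$. This form is symmetric. The
logarithmic mean of two numbers is at most their arithmetic mean, so every
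coefficient is at least $2$. Hence
$\inner{\mathcal Ce,e}\ge2\tr(e^2)=2c_V\dim V\,|e|^2$.
\end{proof}

\subsection{Proof of the Trace Estimate}

By the theorems of Rademacher and Fubini, almost every $y$ has the following
property: $w(\cdot,z)$ is differentiable at $y$ for almost every $z$. Fix such
a $y$, and put
$$\xi_z=d_y\log w(\cdot,z),\qquad P_z=w(y,z)\,\widehat{\phi(z)} .$$
Then $|\xi_z|\le s$, $P_z\ge0$ and $\int P_z\,dz=P(y)$. By dominated
convergence, $P$ is differentiable at $y$, with
$d_yP=\int\xi_z\otimes P_z\,dz$.

After translating all these operators by an element of $G$, we may assume
that $\pr P(y)=o$. Lemma \ref{lem:dpr} gives
$$d_yF=\mathcal C^{-1}\int_Y\xi_z\otimes J\mathcal L(P_z)\,dz .$$
Each $\mathcal L(P_z)$ is nonnegative, and these operators integrate to the
identity. By (\ref{eq:moment}),
$$\|d_yF\|_1\le\frac{s}{2c_V\dim V}\int_Y|\lambda|\tr\mathcal L(P_z)\,dz
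=\frac{s\,|\lambda|}{2c_V}.\qquad\diamond$$

\medskip
The degree formula for Lipschitz maps and (\ref{eq:amgm}) now give
\begin{equation}\label{eq:degree}
|\deg f|\Vol(M)\le\int_N|\Jac F|\,dg'\le
\left(\frac{s\,|\lambda|}{2n\,c_V}\right)^n\Vol(N,g').
\end{equation}

\subsection{Limits of the method}\label{sec:caution}

Summing over the powers of a single element of $\pi_1(N)$ shows that
$h_t(f)\ge t\,h_X\,L(f)$. So one very short closed curve makes Theorem
\ref{thm:main} much weaker than (\ref{eq:conj}). We cannot take $t=0$, because
$V$ would then be trivial.

For real groups there is a second loss. The constant obtained in
\S\ref{sec:large} contains the factor $(\dim G/2n)^n$. For $\SO(p,q)$ the
ratio $\dim G/2n$ is close to $(p+q)^2/4pq$. This is the reason for the
condition on $p-q$ in Theorem \ref{thm:large}.

\section{An auxiliary barycenter}\label{sec:bary}

In this section $X$ is as in Theorem \ref{thm:large}. The letters $c$ and $C$
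denote positive universal constants, which may change from line to line.

\subsection{Root estimates}

For large $r$, the restricted root system is classical. Scale $g_0$ so that
the roots are among
$$\pm\epsilon_i\pm\epsilon_j,\qquad\pm\epsilon_i,\qquad\pm2\epsilon_i,$$
with the $\epsilon_i$ orthonormal. In type $A_r$ we work in the hyperplane of
$\R^{r+1}$ where the coordinates sum to zero. We use the following facts from
the classification \cite{He0}.
\begin{itemize}
\item The roots $\epsilon_i\pm\epsilon_j$ which occur have a common
multiplicity $m\in\{1,2,4\}$. The multiplicity of $2\epsilon_i$ is at most
$3$, and that of $\epsilon_i$ is at most $Cr$.
\item The coordinates of $\rho$ satisfy $\rho_i-\rho_{i+1}=m$. Outside type
$A$, we have $0\le\rho_r\le Cr$.
\item $\dim G\le2n(1+C/r)$.
\end{itemize}
In particular $cr^2\le n\le Cr^2$ and $cr^3\le|\rho|^2\le Cr^3$.

Let $\kappa_1\le\dots\le\kappa_n$ consist of $r$ zeros together with the
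numbers $n\inner{\alpha,\rho}/2|\rho|^2$, each repeated $m_\alpha$ times.

\begin{lemma}\label{lem:roots}
We have $\kappa_j\ge c\,j/n$ for all $j\ge Cr$.
\end{lemma}

\begin{proof}
Let $H\ge0$. If $i<j$ and $\inner{\epsilon_i\pm\epsilon_j,\rho}\le H$, then
$j-i\le H$. If $\epsilon_i$ is a root and $\rho_i\le H$, then $i\ge r-H$. So,
counted with multiplicity, at most $Cr(H+1)$ positive roots satisfy
$\inner{\alpha,\rho}\le H$. Since $n/2|\rho|^2\ge c/r$, the lemma follows.
\end{proof}

\subsection{The barycenter and its singular values}

\begin{proposition}\label{prop:anchor}
Suppose that $h(g)<h_X$, and that $f$ is smooth and $\Lambda$-Lipschitz with
$\Lambda\ge1$. Then there is an equivariant $C^1$ map $F_0:Y\to X$ such that,
at every point and for every $\varepsilon\in(0,1]$,
$$\log\det\left(1+\varepsilon\,dF_0^{\,*}dF_0\right)\le
C\varepsilon^{1/4}n+Cr\log(n\Lambda).$$
\end{proposition}

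\begin{proof}
We use the barycenter of \cite{CF2}, with an added quadratic term. Let
$\partial_FX$ be the $G$-orbit of the point at infinity in the direction of
$\rho$. For $x\in X$, let $\nu_x$ be the probability measure on
$\partial_FX$ invariant under the stabilizer of $x$. Let $m_y$ be the
probability measure on $Y$ proportional to $e^{-h_Xd(y,z)}dz$, which exists
because $h(g)<h_X$. Put $\mu_y=\int\nu_{\phi(z)}\,dm_y(z)$.

Let $B(x,\theta)$ be the Busemann function, and put $\delta=h_X/(n\Lambda)$.
Define $F_0(y)$ to be the minimum point of the strongly convex function
$$x\mapsto\int B(x,\theta)\,d\mu_y(\theta)+\frac\delta2\,d(x,\phi y)^2 .$$
The gradient of this function is
$$W(x,y)=\int\nabla B(x,\theta)\,d\mu_y(\theta)-\delta\exp_x^{-1}\phi(y).$$
It is equivariant. It is $C^1$ by dominated convergence, since the cut locus
of $y$ has measure zero. By the implicit function theorem, $F_0$ is
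equivariant and $C^1$, and
$$dF_0=-T^{-1}A,\qquad T=\frac n{h_X}\nabla_xW,\qquad
A=\frac n{h_X}\,\partial_yW .$$

The logarithm of the density of $m_y$ is $2h_X$-Lipschitz in $y$. Also
$|\nabla B|=1$, and $\exp_x^{-1}$ is $1$-Lipschitz. Therefore
$$\|A\|_1\le\frac n{h_X}\,(2h_X+\delta n\Lambda)=3n,$$
so the $i$-th largest singular value of $A$ is at most $3n/i$.

Next let $\tau_1\le\dots\le\tau_n$ be the eigenvalues of $T$. The Hessian of
$\frac12d(\cdot,\phi y)^2$ is at least the identity, so $\tau_i\ge1/\Lambda$.
For $\theta\in\partial_FX$, the Hessian of $B(\cdot,\theta)$ vanishes along a
flat, and its other eigenvalues are $\inner{\alpha,\rho}/|\rho|$. So
$(n/h_X)\nabla^2B$ has eigenvalues $\kappa_1,\dots,\kappa_n$. The sum of the
$i$ smallest eigenvalues is a concave, monotone function of a symmetric
operator. Together with Lemma \ref{lem:roots}, this gives
$$\tau_i\ge\frac{\kappa_1+\dots+\kappa_i}{i}\ge
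\frac12\,\kappa_{\lceil i/2\rceil}\ge\frac{c\,i}n\qquad(i\ge Cr).$$

Let $\sigma_1\ge\dots\ge\sigma_n$ be the singular values of $dF_0$. Weyl's
inequality for a product gives $\sigma_{2i-1}\le3n/(i\tau_i)$. Hence
$\sigma_k\le3n\Lambda$ for all $k$, and $\sigma_k\le C(n/k)^2$ for $k\ge Cr$.
It follows that
$$\sum_k\log(1+\varepsilon\sigma_k^2)\le Cr\log(1+9n^2\Lambda^2)
+\int_0^\infty\log\left(1+\frac{C\varepsilon n^4}{x^4}\right)dx .$$
After the substitution $x=\varepsilon^{1/4}n\,x'$, the integral becomes
$C\varepsilon^{1/4}n$.
\end{proof}

\section{Finishing the proofs}

\subsection{Complex groups}\label{sec:complex}

Let $G$ be complex and $t\in\{\frac12,1,\dots\}$. Let $V$ be the holomorphic
representation with $\lambda=t\rho$. By Lemma \ref{lem:casimir}(1),
$$2|\lambda|=t\,h_X,\qquad\frac{|\lambda|}{2n\,c_V}=\frac1{(1+t)h_X}.$$
Let $\delta_V$ be the infimum of those $s>0$ for which
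$\int_Ye^{-s\,d(y,z)}\|\widehat{\phi(z)}\|\,dz$ is finite.

\begin{proposition}\label{prop:complex}
Suppose that $\deg f\ne0$, and put $\beta=\delta_V/((1+t)h_X)$. Then
$$|\deg f|\Vol(M)\le\beta^n\Vol(N).$$
If equality holds, then $f$ is homotopic to a homothetic covering.
\end{proposition}

\begin{proof}
For $s>\delta_V$, the function $e^{-s\,d(y,z)}$ is an $(s,g)$-weight. Let
$F_s$ be the map it defines. The inequality follows from (\ref{eq:degree}) on
letting $s$ decrease to $\delta_V$.

Suppose that equality holds, so that $\beta>0$. By Theorem \ref{thm:trace},
$$\|dF_s\|_1\le\frac{ns}{(1+t)h_X}.$$
In particular the maps $F_s$ are uniformly Lipschitz as $s$ decreases to
$\delta_V$. A subsequence converges uniformly to a Lipschitz map $F$
homotopic to $f$. In local charts the differentials converge weak-$*$, and
$\|\cdot\|_1$ is convex. So $\|dF\|_1\le n\beta$ almost everywhere.

Orient $N$ so that $\deg f>0$. Then
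$$\beta^n\Vol(N)=\deg f\,\Vol(M)=\int_N\Jac F\,dg,$$
while $\Jac F\le\beta^n$ by (\ref{eq:amgm}). So equality holds in
(\ref{eq:amgm}) almost everywhere, and $\beta^{-1}dF$ is almost everywhere an
orientation-preserving isometry. A Lipschitz map between oriented Riemannian
manifolds whose differential is almost everywhere an orientation-preserving
isometry is a smooth local isometry \cite{KMS}. Applied to the metric
$\beta^2g$, this shows that $F$ is a homothetic covering.

It remains to undo the passage to finite covers made in \S\ref{sec:map}. The
map $F$ lifts to a homothety $Y\to X$ at bounded distance from $\phi$. Let
$\gamma$ belong to the original group $\pi_1(N)$. Then
$f_*(\gamma)^{-1}F\gamma F^{-1}$ is an isometry of $X$ with bounded
displacement. Since $X$ has no Euclidean factor, it is the identity. So $F$
descends to the original manifolds, where it is homotopic to $f$ along
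geodesics.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:main}.}
By (\ref{eq:order}), we have
$\|\widehat{\phi(z)}\|\le\|\widehat{\phi(y)}\|\,e^{t\,h_Xd(\phi y,\phi z)}$.
Hence $\delta_V\le h_t(f)$, and Proposition \ref{prop:complex} gives the
inequality and the necessity of the equality condition. Conversely, suppose
that $f$ is a covering which multiplies lengths by $\beta$. Then
$h_t(f)=\beta(1+t)h_X$, and equality holds. $\diamond$

\bigskip\noindent{\bf Proof of Corollary \ref{cor:average}.}
We may assume that $\deg f\ne0$. Let $d'$ be the distance on $Y$ defined by
$g'=\frac23g+\frac13f^*g_0$. By concavity of the square root,
$$d'(y,z)\ge\tfrac23\,d(y,z)+\tfrac13\,d(\phi y,\phi z).$$
So for $s>\frac32h_X$,
$$-s\,d'(y,z)+\tfrac12h_X\,d(\phi y,\phi z)\le-\tfrac23\,s\,d(y,z).$$
Here $\frac23s>h_X\ge h(g)$, and the volume forms of $g$ and $g'$ are
comparable. Thus $h_{1/2}(f)\le\frac32h_X$ for the metric $g'$, and Theorem
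\ref{thm:main} applies. $\diamond$

\bigskip\noindent{\bf Proof of Corollary \ref{cor:length}.}
Take $t=\frac12$ and write $L=L(f)$. For $\gamma\in\pi_1(N)$, let
$a_\gamma\in G$ be a lift of $f_*\gamma$. By (\ref{eq:order}), applied to the
powers of $a_\gamma$, its spectral radius on $V$ is at most
$$e^{|\lambda|\ell(f_*\gamma)}\le e^{|\lambda|L\,d(y,\gamma y)}.$$

Since $\deg f\ne0$, the group $f_*\pi_1(N)$ has finite index in $\pi_1(M)$.
By the Borel density theorem and Burnside's theorem, finitely many operators
$a_{\gamma_1},\dots,a_{\gamma_k}$ span $\operatorname{End}V$. Hence
$$\|a_\gamma\|\le C_1\max_j|\tr(a_\gamma a_{\gamma_j})|
\le C_2\,e^{|\lambda|L\,d(y,\gamma y)},$$
with $C_1$ and $C_2$ independent of $\gamma$. As $N$ is compact, it follows
that $\|\widehat{\phi(z)}\|\le C_3\,e^{2|\lambda|L\,d(y,z)}$ for all $z$.
Therefore $\delta_V\le h(g)+\frac12h_XL$, and Proposition \ref{prop:complex}
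applies. For a covering which multiplies lengths by $\beta$, we have
$L=h(g)/h_X=\beta$, so equality holds. $\diamond$

\subsection{Large rank}\label{sec:large}

{\bf Proof of Theorem \ref{thm:large}.}
Fix $s>h(g)$ and replace $g$ by $(s/h_X)^2g$. Then $h(g)<h_X$, and $f$ is
$\Lambda$-Lipschitz. It suffices to prove, for this metric, that
\begin{equation}\label{eq:goal}
|\deg f|\Vol(M)\le e^{Cn^{8/9}}\Lambda^{Cr}\Vol(N,g),
\end{equation}
and then to let $s$ decrease to the original entropy.

We first choose the representation. Put $\tau=r^{-8/9}$, and let $\lambda$
have coordinates $2\lfloor\tau\rho_i/2\rfloor$. In type $A$, project this
vector to the hyperplane where the coordinates sum to zero. Then $\lambda$
satisfies the Cartan--Helgason condition, and
$$|\lambda-\tau\rho|\le2\sqrt{r+1}\le C|\rho|/r .$$
Let $\vartheta$ be the angle between $\lambda$ and $\rho$, and put
$\varepsilon=|\lambda|/|\rho|$. For $r\ge r_0$ we have $\lambda\ne0$ and
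\begin{equation}\label{eq:angle}
\varepsilon\le2r^{-8/9},\qquad\sin\vartheta\le Cr^{-1/9}\le\tfrac12 .
\end{equation}
Let $V$ be the spherical representation with highest restricted weight
$\lambda$.

Let $F_0$ be the map of Proposition \ref{prop:anchor}, and define
$$w(y,z)=\frac{e^{-h_Xd(y,z)}}
{\tr\left(\widehat{F_0(y)}^{\,-1}\,\widehat{\phi(z)}\right)},\qquad
g'=g+\varepsilon F_0^*g_0 .$$
The function $w$ is invariant. We have
$w(y,z)\,\widehat{\phi(z)}\le e^{-h_Xd(y,z)}\,\widehat{F_0(y)}$, so the
integral defining $P(y)$ converges. By (\ref{eq:order}), the logarithm of the
denominator is $2|\lambda|$-Lipschitz as a function of the point $F_0(y)$,
and $2|\lambda|=\varepsilon h_X$. So along a tangent vector $v$, the function
$\log w(\cdot,z)$ changes at a rate at most
$$h_X\big(|v|+\varepsilon|dF_0v|\big)\le h_X\sqrt{1+\varepsilon}\ |v|_{g'} .$$
Thus $w$ is an $(h_X\sqrt{1+\varepsilon},g')$-weight.

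By Lemma \ref{lem:casimir}(2),
$$\frac{h_X|\lambda|}{2n\,c_V}
=\frac{|\lambda|\,|\rho|\dim G}{n\inner{\lambda,\lambda+2\rho}}
\le\frac{\dim G}{2n\cos\vartheta}.$$
Combining this with (\ref{eq:degree}), (\ref{eq:angle}) and the bound
$\dim G\le2n(1+C/r)$, we get
$$|\deg f|\Vol(M)\le\exp\left(Cn\,r^{-2/9}\right)\Vol(N,g').$$
Proposition \ref{prop:anchor} and (\ref{eq:angle}) give
$$\Vol(N,g')\le\exp\left(Cn\,r^{-2/9}+Cr\log(n\Lambda)\right)\Vol(N,g).$$
Since $n$ is comparable to $r^2$, both $n\,r^{-2/9}$ and $r\log n$ are at most
$Cn^{8/9}$. This proves (\ref{eq:goal}). $\diamond$

\end{document}
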